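\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=0.95in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\hgt}{ht}

\title{Lattice animals and lattice trees are polynomially sub-ballistic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A uniformly random lattice animal or lattice tree with $n$ vertices in $\Z^d$ is predicted to have diameter $n^{\nu+o(1)}$ for some $\nu=\nu(d)<1$. In low dimensions, and in particular for polyominoes, it appears not to have been known even that the diameter is $o(n)$. We prove that $\nu<1$ in every dimension $d\geq2$: with high probability the diameter is at most
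\[
n^{11/12+o(1)} \quad\text{if } d=2, \qquad\qquad n^{11/13+o(1)} \quad\text{if } d\geq 3.
\]
We also show that the intrinsic diameter is at most $n^{21/22+o(1)}$. The proof builds on Hutchcroft's approach to the Hammersley--Welsh bound (\emph{Electron.\ Commun.\ Probab.,} 2018), in which critical generating functions are controlled by grading them by height.
\end{abstract}

\section{Introduction}

Let $d\geq2$. A \textbf{lattice animal} is a finite, non-empty, connected set of vertices of $\Z^d$; the planar ones are also called polyominoes. A \textbf{lattice tree} is a finite connected subgraph of $\Z^d$ that has no cycles. These are the standard lattice models of a branched polymer in dilute solution \cite{LI}, and an account of their rigorous theory may be found in \cite{JvRbook}. Everything below applies to either model, so we fix one of the two and call its elements \textbf{polymers}.

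We identify polymers that are translates of each other. Let $|A|$ be the number of vertices of the polymer $A$, and let $t_n$ be the number of polymers with $n$ vertices. Klarner \cite{Klarner} proved for animals, and Klein \cite{Klein} for trees, that $t_{n+m}\geq t_nt_m$ and that $t_n$ grows at most exponentially. The \textbf{growth constant} $\lambda=\lim_{n\to\infty}t_n^{1/n}$ therefore exists and is finite, and
\[
t_n\leq\lambda^n
\]
for every $n\geq1$. Let $\PP_n$ be the uniform measure on polymers with $n$ vertices, let $\EE_n$ be its expectation, and write $\diam(A)$ for the diameter of $A$ in the $\ell^\infty$ norm.

The most basic geometric question about a random polymer is how large it is. The prediction is that $\diam(A)=n^{\nu+o(1)}$ with high probability under $\PP_n$, where
\[
\nu=\begin{cases}
0.641\ldots & d=2\\
1/2 & d=3\\
5/12 & d=4\\
1/4 & d\geq8.
\end{cases}
\]
The first value is numerical \cite{Jensen}, the next two come from the dimensional reduction argument of Parisi and Sourlas \cite{PS}, and the last is the mean-field value \cite{LI}. For lattice trees in high dimensions, Hara and Slade \cite{HS} proved that the radius of gyration has order $n^{1/4}$, and the lace expansion for this model has since been carried out for all $d\geq16$ \cite{FvdH}. There is also a continuum model of touching spheres, which Brydges and Imbrie \cite{BI} solved exactly and whose diameter in three dimensions was shown to have order $n^{1/2}$ by Kenyon and Winkler \cite{KW}.

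Neither method applies to low-dimensional lattices. There, the best upper bound that we know of is $\diam(A)\leq(1-c)n$, a consequence of the pattern theorem of Madras \cite{Madras99}. This leaves open the possibility that a typical polyomino is a long, thin string. For self-avoiding walk the same possibility was excluded by the sub-ballisticity theorem of Duminil-Copin and Hammond \cite{DCH}, who asked for a power saving \cite[Question 1]{DCH}. Their theorem was recently made quantitative by Arik\"ok, Panagiotis, Pischke and Powell \cite{APPP}, with the bound $n/\exp(c\log^*n)$. Both papers depend on unfolding and on Kesten's renewal theory for bridges.

We prove a power saving for branched polymers in all dimensions. Put
\[
\nu_*=\begin{cases}11/12 & d=2\\ 11/13 & d\geq3.\end{cases}
\]
Throughout, $c$ and $C$ are positive constants that depend only on $d$ and may change from line to line.

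\begin{thm}\label{thm:main}
Let $d\geq2$. There exists $C$ such that
\[
\EE_n[\diam(A)]\leq Cn^{\nu_*}(\log n)^{2-2\nu_*}
\quad\text{and}\quad
\PP_n\bigl(\diam(A)\geq Cn^{\nu_*}(\log n)^{2-2\nu_*}\bigr)\leq e^{-(\log n)^2}
\]
for every $n\geq2$.
\end{thm}

Theorem \ref{thm:main} follows from a tail bound that covers all scales up to the ballistic one.

\begin{thm}\label{thm:quant}
Let $d\geq2$. Then
\[
\PP_n\bigl(\diam(A)\geq vn\bigr)\leq\exp\Bigl[C(\log n)^2-c\,v^{1/(1-\nu_*)}\,n\Bigr]
\]
for every $n\geq2$ and $0<v\leq1$.
\end{thm}

The method also controls the \textbf{intrinsic diameter} $\diam_{\mathrm{int}}(A)$, which is the largest distance between two vertices of $A$ measured along paths in $A$.

\begin{thm}\label{thm:int}
Let $d\geq2$. Then
\[
\PP_n\bigl(\diam_{\mathrm{int}}(A)\geq vn\bigr)\leq\exp\bigl[C(\log n)^2-c\,v^{22}n\bigr]
\]
for every $n\geq2$ and $0<v\leq1$. In particular, $\diam_{\mathrm{int}}(A)\leq Cn^{21/22}(\log n)^{1/11}$ with high probability.
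\end{thm}

Let us describe the proof and its relation to Hutchcroft's note \cite{Hut}. He considers the generating function $a(z;h)$ of self-avoiding bridges of height $h$, and observes that supermultiplicativity in $h$ and left-continuity in $z$ force $a(z_c;h)\leq1$ at the critical point. This gives $a((1-\eps)z_c;h)\leq(1-\eps)^h$. He then improves the rate of decay by separating long bridges from short ones and applying the theorem of Duminil-Copin and Hammond to the short ones. We use the same critical bound and the same separation for polymers, but the implication runs the other way. We improve the rate of decay directly, and sub-ballisticity is the conclusion.

The improvement comes from two estimates involving the total weight $F(z)$ of all polymers. When $F(z)$ is large, there are many ways to \emph{attach} branches to the side of a tall polymer, and the critical bound shows that tall polymers have small weight. This step uses the sliding construction of Madras \cite{Madras95}. When $F(z)$ is small, we \emph{cut} a tall, thin polymer into many pieces, which is again possible in too many ways unless such polymers have small weight. The obstacle here is that a piece, unlike a piece of a walk, does not show where it was attached. The main new ingredient is a rule for guessing the attachment points. Its probability of success is polynomial in the ratio of size to height of the original polymer, however large the pieces are.

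\begin{remark}
The statement at the heart of Theorem \ref{thm:quant} is that the total $z$-weight of polymers of height $h$ satisfies
\[
a\bigl((1-\eps)z_c;h\bigr)\leq\exp[-c\,\eps^{\nu_*}h]
\]
for every $h\geq1$ and $0<\eps\leq1/2$, where $z_c=1/\lambda$. In other words, the correlation length is $O(\eps^{-\nu_*})$.
\end{remark}

\section{Proof}

\subsection{Counting polymers by height}

A \textbf{level} is a hyperplane of $\Z^d$ on which the $d$th coordinate is constant. The \textbf{height} $\hgt(A)$ of a polymer is the number of levels that it meets. For $z>0$, $h\geq1$ and $p\in\{0,1\}$, define
\[
a(z;h)=\sum_{A:\,\hgt(A)=h}z^{|A|}
\qquad\text{and}\qquad
F_p(z)=\sum_A\hgt(A)^pz^{|A|}=\sum_{h\geq1}h^pa(z;h).
\]
These are finite when $z<z_c=1/\lambda$. Note that $z_c\leq1$.

Two polymers can be stacked by placing the lexicographically first vertex in the lowest level of one directly above the lexicographically first vertex in the highest level of the other. For trees we add the edge between these vertices. The heights add, and the two polymers can be read off from the result once their heights are known. Hence $a(z;h+h')\geq a(z;h)a(z;h')$. Since also $a(z;h)\geq z^h$, Fekete's lemma shows that for $0<z<z_c$ the limit
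\[
\xi(z)=\lim_{h\to\infty}-\frac1h\log a(z;h)
\]
exists and is finite, and that
\begin{equation}\label{eq:abound}
a(z;h)\leq e^{-\xi(z)h}
\end{equation}
for every $h\geq1$. The next lemma and its proof are those of \cite{Hut}, transferred from bridges to polymers.

\begin{lemma}\label{lem:critical}
$a(z_c;h)\leq1$ for every $h\geq1$.
\end{lemma}

\begin{proof}
Let $z<z_c$. The numbers $a(z;h)$ are summable in $h$, so $\xi(z)\geq0$, and \eqref{eq:abound} gives $a(z;h)\leq1$. Now let $z\uparrow z_c$ and use monotone convergence.
\end{proof}

From now on we always write
\[
z=(1-\eps)z_c\qquad\text{with}\qquad 0<\eps\leq1/2.
\]
Lemma \ref{lem:critical} implies that
\begin{equation}\label{eq:large}
\sum_{A:\,\hgt(A)=h,\ |A|\geq Lh}z^{|A|}\leq(1-\eps)^{Lh}a(z_c;h)\leq e^{-\eps Lh}
\end{equation}
for every $L\geq1$. Every polymer has $|A|\geq\hgt(A)$, so the case $L=1$ gives $\xi(z)\geq\eps$. Our task is to improve this to $\xi(z)\geq c\eps^{\nu_*}$.

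We will cut polymers along a canonical spanning tree $T(A)$. If $A$ is a lattice tree, let $T(A)=A$. If $A$ is an animal, order the edges of $\Z^d$ lexicographically by their midpoints and let $T(A)$ be the minimal spanning tree of the graph induced by $A$. This definition commutes with translations. Every subtree of $T(A)$ defines a polymer $B$, and
\begin{equation}\label{eq:hereditary}
\text{$T(B)$ is equal to that subtree.}
\end{equation}
Indeed, in the case of animals, an edge induced by $B$ that is not in $T(A)$ is the largest edge of the cycle that it forms with $T(A)$. This cycle lies in $B$, so the edge is not in $T(B)$ either.

To turn counting bounds into probabilities we need a lower bound on $t_n$. The following is due to Janse van Rensburg \cite{JvR92} for trees; see Bui \cite{Bui} for polyominoes. We include the short proof.

\begin{lemma}\label{lem:lower}
$t_n\geq\lambda^n\exp[-C(\log n)^2]$ for every $n\geq2$.
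\end{lemma}

\begin{proof}
Consider a rooted tree with degrees at most $2d$ and more than $k\geq1$ vertices. Take a vertex, as far from the root as possible, whose subtree has more than $k$ vertices. One of its children has a subtree of size between $k/2d$ and $k$.

Let $|A|=2n$. Starting from $T(A)$ and $k=n$, repeatedly remove such a subtree and subtract its size from $k$. After $r\leq C\log n$ steps we reach $k=0$. Thus $A$ can be assembled from one polymer of size $n$ and $r$ polymers of total size $n$. There are at most $n^r$ choices for their sizes, at most $t_n^2$ choices for the polymers given the sizes (by supermultiplicativity), and at most $(4dn^2)^r$ ways to reattach them. Hence $t_{2n}\leq\exp[C(\log n)^2]t_n^2$. Iterating this gives
\[
\log\lambda\leq\frac{\log t_n}{n}+C\sum_{j\geq0}\frac{(\log(2^jn))^2}{2^jn},
\]
and the last sum is $O((\log n)^2/n)$.
\end{proof}

\subsection{Attaching branches}

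Put $q=0$ if $d=2$ and $q=1$ if $d\geq3$, so that $\nu_*=11/(12+q)$. The first of our two estimates is a generating function version of the argument of Madras \cite{Madras95}, in which many branches are attached at once.

\begin{prop}\label{prop:attach}
$\xi(z)\geq\frac14z_c\,\eps\,F_q(z)$.
\end{prop}

The gain for $d\geq3$ comes from a standard fact about sums of planar paths.

\begin{lemma}\label{lem:sumset}
Let $P$ and $Q$ be the vertex sets of two paths in $\Z^2$ with end-to-end vectors $x$ and $y$. Then $|P-Q|\geq|\det(x,y)|$.
\end{lemma}

\begin{proof}
We may assume that $\det(x,y)\neq0$. Let $u\in\Z^2$. The sets $P+\Z x$ and $u+Q+\Z y$ are traced by doubly infinite periodic lattice paths with non-parallel directions. These paths cross, and so they share a vertex. Hence $P-Q$ meets every coset of the subgroup $\Z x+\Z y$, whose index is $|\det(x,y)|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:attach}]
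Fix a representative of each translation class of polymers, and let $\pi:\Z^d\to\Z^{d-1}$ be the map that deletes the first coordinate. Let $h>m\geq1$ and let $A$ have height $h$. A \textbf{placement} for $A$ is a pair $(B,u)$, where $B$ is a polymer with $|B|\leq m$ and $u\in\pi(A)-\pi(B)$. We first claim that
\begin{equation}\label{eq:placements}
\sum_{(B,u)}z^{|B|}\geq\frac{h-1}{2}F_{q,m},
\qquad\text{where}\qquad
F_{q,m}=\sum_{|B|\leq m}\hgt(B)^qz^{|B|}.
\end{equation}
We always have $|\pi(A)-\pi(B)|\geq h$, and this proves \eqref{eq:placements} when $d=2$.

Suppose that $d\geq3$. Let $w$ be the number of values taken by the second coordinate on $B$, and let $\bar B$ be obtained from $B$ by negating that coordinate. The projections of $A$ and $B$ onto the plane of the second and $d$th coordinates contain paths with end-to-end vectors of the form $(s,h-1)$ and $(w-1,t)$. By Lemma \ref{lem:sumset},
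\[
|\pi(A)-\pi(B)|+|\pi(A)-\pi(\bar B)|
\geq|st-(h-1)(w-1)|+|st+(h-1)(w-1)|\geq2(h-1)(w-1).
\]
The average of the two terms on the left is therefore at least $\max\{h,(h-1)(w-1)\}\geq(h-1)w/2$. Summing over $B$ and interchanging the second and $d$th coordinates gives \eqref{eq:placements}.

Next, given any set $\mathcal S$ of placements for $A$, we build a larger polymer. We start from $A$ and treat the elements of $\mathcal S$ in some fixed order. Suppose that the current polymer is $A'$ and the next placement is $(B,u)$. The translate $B+(s,u)$ is far from $A'$ when $s$ is large, and it meets $A$ for some $s\in\Z$. Take the largest $s$ for which its graph distance in $\Z^d$ from $A'$ is at most $2$. This distance is then exactly $2$. Add $B+(s,u)$ to $A'$, together with a vertex adjacent to both, which we call a \textbf{link}. For trees, also add one edge from the link to each of the two parts.

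The final polymer has height between $h$ and $h+2m$, because each added translate shares a level with $A$. If its links are deleted, the components that remain are $A$ and the added translates, and $A$ is the only one with more than $m$ vertices. The final polymer and its set of links therefore determine $A$ and $\mathcal S$.

Since $z_c=z+\eps z_c$, every polymer $A'$ satisfies
\[
z_c^{|A'|}=\sum_{S}(\eps z_c)^{|S|}z^{|A'|-|S|},
\]
where $S$ ranges over the sets of vertices of $A'$. We keep only the terms in which $A'$ comes from the construction above and $S$ is its set of links. Using Lemma \ref{lem:critical}, the inequality $1+x\geq e^{x/2}$ for $0\leq x\leq1$, and \eqref{eq:placements}, we obtain
\begin{align*}
2m+1\geq\sum_{h'=h}^{h+2m}a(z_c;h')
&\geq\sum_{A:\,\hgt(A)=h}z^{|A|}\prod_{(B,u)}\bigl(1+\eps z_cz^{|B|}\bigr)\\
&\geq a(z;h)\exp\Bigl[\tfrac14z_c\,\eps\,(h-1)F_{q,m}\Bigr].
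\end{align*}
The result follows on letting $h\to\infty$ and then $m\to\infty$.
\end{proof}

As a by-product we recover an averaged form of the bound $t_n\leq Cn^{-1/2}\lambda^n$ from \cite{Madras95}.

\begin{corollary}\label{cor:F}
$F_0(z)\leq C\eps^{-1/2}$.
\end{corollary}

\begin{proof}
By \eqref{eq:abound} we have $F_0(z)\leq1/\xi(z)$, and by Proposition \ref{prop:attach} we have $\xi(z)\geq c\eps F_0(z)$.
\end{proof}

\subsection{Cutting into pieces}

We begin with the rule for guessing attachment points, which makes sense for an arbitrary finite tree $T$. Root $T$ at a vertex $r$, and write $T_v$ for the subtree formed by $v$ and its descendants. The \textbf{descent} from $r$ is the following random path. On reaching a vertex $v$, it either stops or moves to a child $u$ of $v$, with probabilities proportional to $1$ for stopping and to $|T_u|^2$ for moving to $u$. Let $Q_r(v)$ be the probability that it stops at $v$. The weights at $v$ add up to at most $|T_v|^2$, so a telescoping product shows that
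\begin{equation}\label{eq:telescope}
\text{the descent visits $v$ with probability at least $(|T_v|/|T|)^2$,}
\qquad\text{and}\qquad Q_r(v)\geq|T|^{-2}.
\end{equation}
Define a probability measure on ordered pairs of vertices of $T$ by
\[
\Pi_T(x,y)=\frac1{|T|}\sum_{r\in T}Q_r(x)\,Q_x(y).
\]
That is, we descend from a uniform vertex to find $x$, and then descend from $x$ to find $y$.

Let $v_1,\ldots,v_N$ be a path in $T$. Let $W_i$ be the component of $v_i$ once the edges of this path have been deleted, and put $w_i=|W_i|$ and $S(i,j)=w_i+\cdots+w_j$. Define
\[
\alpha_j=w_j^2\prod_{i<j}\left(1+\frac{w_i^2}{S(i+1,j)^2}\right)
\qquad\text{and}\qquad
\beta_j=w_j^2\prod_{i>j}\left(1+\frac{w_i^2}{S(j,i-1)^2}\right).
\]
The next lemma shows that $\alpha_j$ and $\beta_j$ bound the cost of guessing $v_j$ when it is the last or the first path vertex of a piece.

\begin{lemma}\label{lem:guess}
Let $1\leq j\leq j'\leq N$, and let $T'$ be the subtree spanned by $W_j\cup\cdots\cup W_{j'}$. Then
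\[
\Pi_{T'}(v_j,v_{j'})\geq\frac{1}{16\,\beta_j\,\alpha_{j'}}.
\]
\end{lemma}

\begin{proof}
Computing $\beta_j$ and $\alpha_{j'}$ in $T'$ rather than in $T$ only removes factors that exceed $1$. We may therefore assume that $j=1$, $j'=N$ and $T'=T$.

Consider the descent from $v_1$. At $v_i$ with $i<N$, the move to $v_{i+1}$ has weight $S(i+1,N)^2$, and the other options have total weight at most $w_i^2$. At $v_N$ the descent stops with probability at least $w_N^{-2}$. Hence $Q_{v_1}(v_N)\geq1/\alpha_N$.

Let $k$ be minimal with $S(1,k)\geq|T|/2$. The set $W_k\cup\cdots\cup W_N$ contains at least half of the vertices of $T$, so it is enough to show that $Q_r(v_1)\geq1/(8\beta_1)$ for each $r$ in this set. If $k=1$, then \eqref{eq:telescope} gives $Q_r(v_1)\geq|T|^{-2}\geq1/(4w_1^2)\geq 1/(4\beta_1)$. If $k\geq2$, then the subtree of $v_{k-1}$ has $S(1,k-1)$ vertices when $T$ is rooted at $r$. By \eqref{eq:telescope}, the descent from $r$ visits $v_{k-1}$ with probability at least
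\[
\frac{S(1,k-1)^2}{|T|^2}\geq\frac14\left(1+\frac{w_k}{S(1,k-1)}\right)^{-2}\geq\frac18\left(1+\frac{w_k^2}{S(1,k-1)^2}\right)^{-1}.
\]
As in the previous paragraph, it then continues to $v_1$ and stops there with probability at least
\[
w_1^{-2}\prod_{1<i<k}\left(1+\frac{w_i^2}{S(1,i-1)^2}\right)^{-1}.
\]
The product of the last two bounds is at least $1/(8\beta_1)$.
\end{proof}

These costs are small at most points of a path that carries a fair share of the vertices of the tree. The following inequality is reminiscent of the exponential integrability of Marcinkiewicz integrals due to Carleson and Zygmund \cite{Zygmund}.

\begin{lemma}\label{lem:moment}
$\sum_{j=1}^N\alpha_j^{1/5}\leq12|T|$ and $\sum_{j=1}^N\beta_j^{1/5}\leq12|T|$.
\end{lemma}

\begin{proof}
By reversing the path, it suffices to treat $\alpha$. The function $f(s)=(1+s^{-2})^{1/5}-1$ is positive and decreasing on $(0,\infty)$. Integration by parts gives
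\[
I:=\int_0^\infty f(s)\,ds=\frac25\int_0^\infty s^{-2/5}(1+s^2)^{-4/5}\,ds
=\frac{\Gamma(3/10)\,\Gamma(1/2)}{5\,\Gamma(4/5)}
\leq\frac{2.992\cdot1.773}{5\cdot1.164}<\frac{11}{12}.
\]
For $i<j$ let $\kappa_{ij}=f(S(i+1,j)/w_i)$, and put $P_j=\prod_{i<j}(1+\kappa_{ij})$. Then $\alpha_j^{1/5}=w_j^{2/5}P_j\leq w_jP_j$. Since $\kappa_{ij}$ is decreasing in $j$, we have
\[
P_j=1+\sum_{i<j}\kappa_{ij}\prod_{k<i}(1+\kappa_{kj})\leq1+\sum_{i<j}\kappa_{ij}P_i.
\]
Moreover, $\sum_{j>i}w_j\kappa_{ij}$ is a lower Riemann sum for part of the integral $\int_0^\infty f(s/w_i)\,ds=Iw_i$. Multiplying the last display by $w_j$ and summing over $j$ yields
\[
\sum_jw_jP_j\leq|T|+I\sum_iw_iP_i,
\]
and so $\sum_jw_jP_j\leq|T|/(1-I)\leq12|T|$.
\end{proof}

We can now prove the second of our two estimates. Let $\ell_0(A)$ be the largest number of vertices on a path in $T(A)$, and let $\ell_1(A)=\hgt(A)$. Note that $\ell_0(A)$ is at least as large as both $\hgt(A)$ and $\diam_{\mathrm{int}}(A)$.

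\begin{prop}\label{prop:cut}
Let $p\in\{0,1\}$. For every integer $h\geq1$ and every $L\geq1$,
\[
\sum_{A:\,\ell_p(A)\geq h,\ |A|\leq Lh}z^{|A|}
\leq C\eps^{-4}\exp\left[-\frac{c\,h}{\bigl(L^{10}F_p(z)\bigr)^{1/(p+1)}}\right].
\]
\end{prop}

\begin{proof}
Write $\Sigma$ for the sum on the left, and set
\[
M=16(48L)^{10},\qquad
g=\left\lceil\bigl(2de\,MF_p(z)\bigr)^{1/(p+1)}\right\rceil,\qquad
K=\left\lfloor\frac{h}{5g}\right\rfloor.
\]
Since $F_p(z)\geq z\geq z_c/2$, we have $g\leq C(L^{10}F_p(z))^{1/(p+1)}$. It is therefore enough to prove that
\begin{equation}\label{eq:goal}
\Sigma\leq2d\,\eps^{-4}e^{-(K-1)}.
\end{equation}
For $K\leq1$ this follows from $\Sigma\leq\sum_{n\geq1}(1-\eps)^n\leq\eps^{-1}$. Assume then that $K\geq2$, so that $h\geq10$.

For each polymer $A$ counted by $\Sigma$, we fix a path $v_1,\ldots,v_N$ in $T(A)$ and indices $j_1<\cdots<j_{h-1}$ as follows. If $p=0$, take a path with $h$ vertices and let $j_k=k$. If $p=1$, take a path from the lowest level of $A$ to the highest. Number the levels upwards from $1$, and let $v_{j_k+1}$ be the first vertex of the path in level $k+1$, so that $v_{j_k}$ is in level $k$.

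Call $k\in\{1,\ldots,h-1\}$ \textbf{good} if $\alpha_{j_k}\leq(48L)^5$ and $\beta_{j_k+1}\leq(48L)^5$. Since $|A|\leq Lh$, Lemma \ref{lem:moment} shows that each of the two conditions fails for at most $h/4$ values of $k$. The number of good values is thus at least $h/2-1\geq2h/5\geq2Kg$. Split the first $2Kg$ of them into $2K$ consecutive groups of size $g$, and choose one value from each of the odd-numbered groups. There are $g^K$ such choices $k_1<\cdots<k_K$, and each has $k_{i+1}-k_i>g$.

Given a choice, delete from $T(A)$ the edge between $v_{j_k}$ and $v_{j_k+1}$ for each chosen $k$. This leaves polymers $B_0,\ldots,B_K$, listed in the order in which the path visits them. Let $y_{i-1}\in B_{i-1}$ and $x_i\in B_i$ be the endpoints of the $i$th deleted edge. By \eqref{eq:hereditary} and Lemma \ref{lem:guess},
\begin{equation}\label{eq:piece}
\hgt(B_i)^p\,\Pi_{T(B_i)}(x_i,y_i)\geq\frac{g^p}{M}\qquad\text{for }1\leq i\leq K-1.
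\end{equation}
Here we used that, when $p=1$, the piece $B_i$ meets the levels $k_i+1$ and $k_{i+1}$.

The polymer $A$ and the choice can be recovered from the directions of the $K$ deleted edges together with the marked pieces
\[
(B_0,y_0),\quad(B_1,x_1,y_1),\quad\ldots,\quad(B_{K-1},x_{K-1},y_{K-1}),\quad(B_K,x_K),
\]
each taken up to translation. We sum over all such data, giving each of the two end pieces the weight $z^{|B|}$ and each middle piece the weight $z^{|B|}\hgt(B)^p\,\Pi_{T(B)}(x,y)$. Because $\Pi_{T(B)}$ is a probability measure, each middle piece contributes exactly $F_p(z)$ to this sum. Each end piece contributes $\sum_nnt_nz^n\leq\eps^{-2}$. Using \eqref{eq:piece}, we conclude that
\[
g^K\left(\frac{g^p}{M}\right)^{K-1}\Sigma\leq(2d)^K\eps^{-4}F_p(z)^{K-1}.
\]
By the definition of $g$, this implies \eqref{eq:goal}.
\end{proof}

\subsection{Proof of the theorems}

The two estimates depend on $F_q(z)$ in opposite ways, so it can be eliminated between them.

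\begin{prop}\label{prop:mass}
$\xi(z)\geq c\,\eps^{\nu_*}$.
\end{prop}

\begin{proof}
Let $L\geq1$. As in \cite{Hut}, we divide the polymers of height $h$ into those with more than $Lh$ vertices and the rest. We apply \eqref{eq:large} to the first class, and Proposition \ref{prop:cut} with $p=q$ to the second. Letting $h\to\infty$ gives
\[
\xi(z)\geq\min\Bigl\{\eps L,\ c\bigl(L^{10}F_q(z)\bigr)^{-1/(q+1)}\Bigr\}.
\]
Take $L=2\xi(z)/\eps$, which is at least $2$. The first term in the minimum is then larger than $\xi(z)$, so $\xi(z)$ is at least the second term. Proposition \ref{prop:attach} states that $F_q(z)\leq2L/z_c$. Hence
\[
\xi(z)^{q+1}\geq cL^{-11}\geq c\,\eps^{11}\xi(z)^{-11},
\]
and the claim follows since $\nu_*=11/(12+q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
If $\diam(A)\geq vn$, then some coordinate takes at least $vn$ values on $A$. We use the symmetry between the coordinates, \eqref{eq:abound}, Proposition \ref{prop:mass}, and the inequality $(1-\eps)^{-1}\leq e^{2\eps}$. These give
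\[
t_n\,\PP_n\bigl(\diam(A)\geq vn\bigr)\leq d\,z^{-n}\sum_{vn\leq h\leq n}a(z;h)
\leq dn\lambda^n\exp\bigl[(2\eps-c\,\eps^{\nu_*}v)n\bigr].
\]
Take $\eps=\delta v^{1/(1-\nu_*)}$. The last exponent becomes $(2\delta-c\delta^{\nu_*})v^{1/(1-\nu_*)}n$, and the factor in parentheses is negative if $\delta$ is a small enough constant. The theorem follows by Lemma \ref{lem:lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $v=C'n^{\nu_*-1}(\log n)^{2-2\nu_*}$, so that $v^{1/(1-\nu_*)}n=(C')^{1/(1-\nu_*)}(\log n)^2$. If $C'$ is a large enough constant, then $\PP_n(\diam(A)\geq vn)\leq e^{-(\log n)^2}$. This follows from Theorem \ref{thm:quant} when $v\leq1$, and the event is empty when $v>1$. The bound on the expectation follows because $\diam(A)\leq n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:int}]
The bound is trivial for $v<1/n$, so suppose that $v\geq1/n$. Apply Proposition \ref{prop:cut} with $p=0$, $h=\lceil vn\rceil$ and $L=1/v$, and bound $F_0(z)$ by Corollary \ref{cor:F}. This gives
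\[
t_n\,\PP_n\bigl(\diam_{\mathrm{int}}(A)\geq vn\bigr)\leq C\eps^{-4}\lambda^n\exp\bigl[(2\eps-c\,\eps^{1/2}v^{11})n\bigr].
\]
Take $\eps=\delta v^{22}$ for a small enough constant $\delta$. Then $\eps^{-4}\leq Cn^{88}$, and Lemma \ref{lem:lower} gives the tail bound. The last assertion is the case $v=Cn^{-1/22}(\log n)^{1/11}$.
\end{proof}

\begin{remark}
Our exponents are well short of the predicted ones, and we prove no lower bound on the diameter beyond the trivial order $n^{1/d}$. We have not tried to optimize them. The number $11$ arises as $1+2\cdot5$: one power of $L$ comes from Proposition \ref{prop:attach}, and five come from guessing each endpoint of a deleted edge. Any guessing rule for which Lemmas \ref{lem:guess} and \ref{lem:moment} hold with $1/\sigma$ in place of $1/5$ would give Theorem \ref{thm:main} with $\nu_*=(2\sigma+1)/(2\sigma+2+q)$.
\end{remark}

\end{document}
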